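\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[utf8]{inputenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cpbar}{\overline{\C P}{}^2}

\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem*{theon}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title[Infinitely many real structures]{Infinitely many real structures on a closed symplectic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anti-symplectic involutions, real blow-ups, real Lagrangians, pseudo-holomorphic annuli}
\subjclass[2020]{Primary: 53D35; Secondary: 53D12, 53D45, 14P25}

\begin{abstract}
We distinguish real symplectic blow-ups by counting halves of real genus one curves along one-parameter families of almost-complex structures. In every dimension $2n\geq 4$ this gives a projective manifold whose Hodge form has infinitely many non-conjugate anti-symplectic involutions, all of them deformation equivalent. In dimension $4$ we also give a simply-connected example. Finally, we show that the uniqueness of symplectic forms on rational surfaces fails in the real category.
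\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a closed symplectic manifold. A real structure on it is an involution $c_X$ with $c_X^*\omega=-\omega$, and its real part $\R X$ is the Lagrangian submanifold of fixed points. Are there only finitely many real structures up to conjugation by symplectomorphisms? For complex projective manifolds, the analogous question is Kharlamov's finiteness problem (see \cite{DIK}, \cite{Kh}). It has a negative answer, due to Lesieutre \cite{Les}, and for surfaces to Dinh, Oguiso and Yu \cite{DO}, \cite{DOY}. Their examples do not carry over to the symplectic setting, because the real structures of a projective manifold which respect a given polarization form finitely many classes. The symplectic results known to us point towards rigidity: see Kharlamov and Shevchishin \cite{KS} for rational surfaces and Kim \cite{Kim} for real tori in $S^2\times S^2$.

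In this article we show that finiteness fails, and that it already fails inside one deformation class. We call two real structures $c$ and $c'$ on $(X,\omega)$ \emph{deformation equivalent} if $c'=hch^{-1}$, where $h$ is a diffeomorphism isotopic to the identity and $h^*\omega$ is joined to $\omega$ by a path of symplectic forms anti-invariant under $c$. Neither smooth topology nor Welschinger's invariants \cite{Wel} can separate such structures.

Our starting point is an idea of Cr\'etois \cite{Cr}. He considers real rational curves on $K3$ surfaces, which have index $-1$ and so do not exist for a generic almost-complex structure. He counts those which appear along a one-parameter family. The count is a homotopy invariant, and he evaluates it on the twistor circle, where each class is holomorphic at a single parameter. We apply this scheme to another problem of index $-1$, that of real genus one curves through a real point. A curve of small area cannot pass through the centre of a large ball. Hence the count makes sense along a path joining structures adapted to two such balls, and it measures a wall between them. For two disjoint balls, we show that the wall can be read in the blow-up. We obtain the following result, which to our knowledge gives the first counterexamples to finiteness (see Theorems \ref{main} and \ref{examples}).

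\begin{theon}
For every $n\geq 2$ there is a complex projective manifold $X$ of dimension $n$, with an integral K\"ahler form $\omega$, such that $(X,\omega)$ has infinitely many deformation equivalent real structures which are pairwise non-conjugate. In fact, no symplectomorphism maps the real part of one of them onto the real part of another. The same holds for an integral symplectic form on the simply-connected manifold $K3\#2\cpbar$.
\end{theon}

For $n=2$, the manifold $X$ is an abelian surface blown up at two points. One of its real structures is algebraic, and the others are not anti-holomorphic for any complex structure tamed by $\omega$ (see Proposition \ref{nonkahler}).

On a rational surface, McDuff \cite{McD2} proved that two cohomologous symplectic forms joined by a path of symplectic forms are isotopic. The same count shows that this theorem has no real version (see Theorem \ref{rational}).

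\begin{theon}
Some integral symplectic form on $\C P^2\#13\cpbar$ has two deformation equivalent real structures, each anti-holomorphic for a compatible complex structure, whose real parts are not related by any symplectomorphism.
\end{theon}

Several other ideas come from earlier work. Kronheimer \cite{Kr} and Bryan and Leung \cite{BL} counted curves in families. Smirnov \cite{Sm} used tori of area smaller than the weight of a blow-up to study symplectic mapping class groups of blown-up tori. His walls have codimension two, whereas ours are real and have codimension one, so that they separate as in the camel theorem \cite{MT}. Using curves of minimal area, and blowing up to turn non-isotopic objects into non-isomorphic ones, goes back to McDuff's examples \cite{McD1}. Our large balls are a variant of a linear embedding of Polterovich (see \cite{Guth}). Without real structures, non-isotopic cohomologous forms in dimension $4$ were found in \cite{LWXZ}; they live on ruled surfaces and are symplectomorphic to each other.

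We count modulo $2$ and in minimal area, so the orientations and the gluing of \cite{Cr} are not needed. Our four-dimensional examples are not minimal and their real parts are disconnected. We do not know whether finiteness holds for minimal $4$-manifolds or for rational surfaces.

\section{Definition of the counts}

\subsection{Moduli space of pseudo-holomorphic annuli}

Let $(X,\omega)$ be a closed symplectic manifold of any dimension. Let $L$ be a closed Lagrangian submanifold, possibly disconnected or non-orientable. We say that $L$ is \emph{integral} if $\omega$ takes integer values on $H_2(X,L;\Z)$. We say that a real symplectic manifold $(X,\omega,c_X)$ is \emph{even} if $\omega$ takes even integer values on the classes $d\in H_2(X;\Z)$ with $(c_X)_*d=-d$. In that case $\R X$ is integral, since a relative cycle $u$ has half the area of its double $u-(c_X)_*u$.

From now on $L$ is integral. Put $Z=\R/\Z\times[0,1]$, with coordinates $(\vartheta,t)$. An \emph{annulus} is a smooth map $u:(Z,\partial Z)\to(X,L)$. We write $\partial_0u$ and $\partial_1u$ for its boundary loops.

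\begin{definition}
An annulus, or its homotopy class, is admissible if it has area $1$ and Maslov index $0$, and if its boundary loops lie in different components of $L$ and are both non-contractible in $L$.
\end{definition}

Let $\J$ be the contractible space of almost-complex structures tamed by $\omega$. For $J\in\J$ and an admissible class $\alpha$, let $\M^\alpha(J)$ be the space of pairs $(\rho,u)$ with $\rho>0$, $u\in\alpha$ and
\begin{equation}\label{cr}
\partial_tu=\rho\,J\,\partial_\vartheta u.
\end{equation}
When $L=\R X$ and $J$ is real, such a map is one half of a real curve of genus one.

\begin{lemma}\label{compact}
Every admissible solution of \eqref{cr} is simple, that is, its injective points are dense. When $J$ varies in a compact subset of $\J$, the space of all admissible solutions $(J,\rho,u)$ is compact in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
By Lazzarini's theorem \cite{Laz}, a finite graph cuts the domain of $u$ into pieces, each of which covers, with some multiplicity, a simple curve with boundary on $L$. These simple curves have positive integer areas. So there is only one piece, its multiplicity is one, and $u$ is simple.

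Take a sequence $(J_i,\rho_i,u_i)$ and use the metrics $|v|^2=\omega(v,J_iv)$. Each path $t\mapsto u_i(\vartheta,t)$ joins two components of $L$, so its length is at least some fixed $\ell>0$. Thus
\[
1=\rho_i^{-1}\int_Z|\partial_tu_i|^2\geq \ell^2/\rho_i,
\]
and $\rho_i$ is bounded away from $0$. By Gromov compactness for curves with boundary \cite{Ye}, a subsequence converges to a nodal curve of area $1$. By integrality, this curve has exactly one non-constant component.

If $\rho_i\to\infty$, the core circle is pinched, and each boundary loop converges to the boundary of its own tree of discs. Neither loop is contractible in $L$, so both trees contain a non-constant disc, which is impossible. Hence we may assume that $\rho_i$ converges in $(0,\infty)$. The limit then has an annulus as a component, and this annulus is non-constant because it meets two components of $L$. So there is no bubble, and the convergence is smooth.
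\end{proof}

A solution is \emph{regular} if the linearization of \eqref{cr} in the variables $(\rho,u)$ is onto. This linearization has index $1$, and the rotations of $Z$ act freely on $\M^\alpha(J)$. We call $J$ regular if all admissible solutions are. Since the solutions are simple, the usual transversality arguments apply (\cite{MS}, Chapter 3). A generic $J$ is regular, and so is a generic family with prescribed regular boundary. One may also prescribe $J$ on a closed set which contains no solution.

\begin{prop}\label{invariant}
For regular $J$, the set $\M^\alpha(J)/S^1$ is finite, and its cardinality $N(\alpha)\in\Z/2\Z$ does not depend on $J$. The number
\[
\nu(X,\omega,L)=\#\{\alpha\text{ admissible}\mid N(\alpha)=1\}
\]
is finite and depends only on the triple $(X,\omega,L)$ up to symplectomorphism.
\end{prop}

\begin{proof}
By Lemma \ref{compact}, the quotient is a compact $0$-manifold, empty for all but finitely many $\alpha$. A generic path in $\J$ gives a compact $1$-dimensional cobordism. A symplectomorphism of triples transports all the data.
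\end{proof}

\subsection{Annuli through a point}

Let $(M,\omega)$ have dimension $4$, let $L\subset M$ be integral, and let $A$ be an admissible class. A pair $(J,x)\in\J\times L$ is \emph{free} if no $(\rho,u)\in\M^A(J)$ satisfies $u(0,0)=x$. This condition is open by Lemma \ref{compact}. It is also generic, since the constrained problem has index $1-2=-1$. Following \cite{Cr}, we look at a path $\delta=(J_\tau,x_\tau)_{\tau\in[0,1]}$ with free ends, and we put
\[
\M^A_\delta=\{(\tau,\rho,u)\mid(\rho,u)\in\M^A(J_\tau),\ u(0,0)=x_\tau\}.
\]

\begin{prop}\label{family}
There is a number $\chi_A(\delta)\in\Z/2\Z$ with the following properties.
\begin{enumerate}
\item It is the cardinality of $\M^A_\delta$ whenever this space is cut out transversally. In particular it vanishes on paths of free pairs.
\item It is invariant under homotopies with fixed ends, and additive under concatenation.
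\item If $J_\tau=J$ is constant and regular, and $\Gamma$ denotes the path $(x_\tau)$, then
\[
\chi_A(\delta)=\sum_{u\in\M^A(J)/S^1}\partial_0u\cdot\Gamma .
\]
\end{enumerate}
\end{prop}

\begin{proof}
After a generic perturbation of $\delta$ with fixed ends, $\M^A_\delta$ is a compact $0$-manifold by Lemma \ref{compact}. A generic homotopy with fixed ends gives a compact $1$-dimensional cobordism. This defines $\chi_A$ and proves the first two points. For the third, make $\Gamma$ transverse to the finitely many loops $\partial_0u$. The elements of $\M^A_\delta$ then correspond to the intersection points.
\end{proof}

\subsection{Real blow-ups}\label{blowups}

Let $(M,\omega,c_M)$ be a closed even real symplectic $4$-manifold and take $L=\R M$. Let $B\subset\C^2$ be the closed ball of radius $2$. A \emph{ball} in $M$ is a symplectic embedding $\iota:B\to M$. It is \emph{real} if it intertwines complex conjugation with $c_M$. A structure $J\in\J$ is \emph{adapted} to $\iota$ if $\iota$ is $J$-holomorphic. The structures adapted to given disjoint balls form a contractible space.

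\begin{lemma}\label{centre}
If $J$ is adapted to a real ball $\iota$, then no $J$-holomorphic annulus of area $1$ meets $\iota(0)$.
\end{lemma}

\begin{proof}
By Schwarz reflection, the part of the annulus inside the ball, together with its conjugate, is a proper holomorphic curve in the interior of $B$. Its area is at most $2$. A proper curve through the origin has area at least $4\pi$, by Lelong's inequality.
\end{proof}

We recall the construction of the blow-up (\cite{MP}, and \cite{Rie} in the real case). On $\C^2\setminus\{0\}$, put
\[
\beta=\frac{1}{2\pi|z|^2}\sum_j(x_j\,dy_j-y_j\,dx_j).
\]
Fix a smooth function $\psi$ on $[0,\infty)$ with $\psi'>0$, $\psi(0)=4$ and $\psi(r)=\pi r$ for $r\geq 2$. The form $d(\psi(|z|^2)\beta)$ extends to a K\"ahler form on the complex blow-up of $B$ at $0$. It is anti-invariant under conjugation, it is standard near $\partial B$, and it gives area $4$ to the exceptional curve. Inserting it into a ball $\iota$ defines the blow-up of $M$ along $\iota$. Adapted structures lift to tame structures on the blow-up. If $\iota$ is real, the blow-up is real and even.

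Replacing $\psi(r)$ by $\epsilon^2\psi(r/\epsilon^2)$, for $0<\epsilon\leq1$, gives a path of such forms. The form with parameter $\epsilon$ only requires the ball of radius $2\epsilon$ to be embedded. We call this \emph{shrinking} the blow-up.

The next proposition turns the one-parameter count into an invariant of a single manifold.

\begin{prop}\label{transfer}
Let $\iota_-$ and $\iota_+$ be disjoint real balls with centres $x_-$ and $x_+$, and let $\varpi:X\to M$ be the blow-up along both. Let $\delta$ be a path in $\J\times\R M$ from $(J_-,x_-)$ to $(J_+,x_+)$, where $J_\pm$ is adapted to $\iota_\pm$. If $\chi_A(\delta)=1$, then there is an admissible class $\alpha$ for $(X,\R X)$ with $\varpi_*\alpha=A$ and $N(\alpha)=1$.
\end{prop}

\begin{proof}
Each ball meets only one component of $\R M$, so no admissible annulus lies in their union. We can therefore choose a regular $J$ adapted to both balls. By Lemma \ref{centre}, $(J_\pm,x_\pm)$ is joined to $(J,x_\pm)$ through free pairs. Since $\J$ is contractible, Proposition \ref{family} gives
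\begin{equation}\label{odd}
\sum_{u\in\M^A(J)/S^1}\partial_0u\cdot\Gamma=1,
\end{equation}
where $\Gamma$ is a path in $\R M$ from $x_-$ to $x_+$.

The annuli of $\M^A(J)$ avoid $x_\pm$. So they lift to regular holomorphic annuli in $X$ with the same Maslov index. The lifts have area $1$: away from the exceptional curves, the two symplectic forms differ by $d((\psi(|z|^2)-\pi|z|^2)\beta)$, and $\beta$ vanishes on $\R^2$. Hence the lifts are admissible. Conversely, a holomorphic annulus in a class $\alpha$ with $\varpi_*\alpha=A$ projects to an element of $\M^A(J)$. So, for such a class, $N(\alpha)$ counts the elements of $\M^A(J)/S^1$ whose lift lies in $\alpha$.

The number $\partial_0u\cdot\Gamma$ depends only on the class of $\partial_0u$ in $H_1(L^\circ;\Z)$, where $L^\circ=\R M\setminus\{x_-,x_+\}$. The surface $\R X$ is obtained by filling the two ends of $L^\circ$ with M\"obius bands. The boundary of a M\"obius band has infinite order in its first homology group. By the Mayer--Vietoris sequence, the map $H_1(L^\circ;\Z)\to H_1(\R X;\Z)$ is thus injective. Therefore $\partial_0u\cdot\Gamma$ depends only on the homotopy class $\alpha$ of the lift of $u$. Grouping the terms of \eqref{odd} according to $\alpha$, we find a class with $N(\alpha)=1$.
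\end{proof}

\subsection{Main result}

For $0<R\leq\infty$, let
\[
W_R=\{(q_1,q_2,p_1,p_2)\in\R/\Z\times(-R,R)\times\R/2\Z\times\R/\Z\},
\]
with the form $dq_1\wedge dp_1+dq_2\wedge dp_2$ and the real structure $(q,p)\mapsto(q,-p)$.

\begin{definition}\label{neck}
A neck of length $R$ in $(M,\omega,c_M)$ is an equivariant symplectic embedding $W_R\subset M$ such that
\begin{enumerate}
\item the torus $T=\{q_2=p_1=0\}$ has infinite order in $H_2(M;\Z)$,
\item the two circles $\{q_2=p_2=0,\ p_1=0\}$ and $\{q_2=p_2=0,\ p_1=1\}$ lie in different components of $\R M$, and both have infinite order in $H_1(\R M;\Z)$.
\end{enumerate}
\end{definition}

\begin{definition}
Two anti-invariant symplectic forms on $(X,c_X)$ are twins if they are joined by a path of anti-invariant symplectic forms, and also by a path of cohomologous symplectic forms.
\end{definition}

If $\omega_0$ and $\omega_1$ are twins, Moser's theorem gives a diffeomorphism $h$ isotopic to the identity with $h^*\omega_0=\omega_1$. Then $c'=hc_Xh^{-1}$ is a real structure on $(X,\omega_0)$ which is deformation equivalent to $c_X$, and $(X,\omega_0,c')$ is isomorphic to $(X,\omega_1,c_X)$.

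\begin{theo}\label{main}
There is a constant $R_0$ with the following property. Let $(M,\omega,c_M)$ be a closed even real symplectic $4$-manifold with a neck of length $R\geq R_0$. Then a real two-point blow-up $(X,\omega_0,c_X)$ of $M$ carries even twins $\omega_k$ of $\omega_0$, for $k\geq1$, such that
\[
\nu(X,\omega_k,\R X)\geq k .
\]
Moreover, the space of real balls in $M$ has infinitely many path components.
\end{theo}

The numbers $\nu(X,\omega_k,\R X)$ are finite, so they take infinitely many values. Hence $(X,\omega_0)$ has infinitely many deformation equivalent real structures whose real parts are pairwise inequivalent under symplectomorphisms. Theorem \ref{main} is proved in \S\ref{proofmain}.

\subsection{Tori, $K3$ surfaces and rational surfaces}\label{exsection}

Take an integer $R\geq R_0$ and let $q_2$ range over $\R/2R\Z$ in the definition of $W_R$. We get an even real symplectic torus $M=T^4$ with a neck of length $R$. Its real part consists of four tori. Here is a simply-connected example.

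\begin{prop}\label{k3}
The smooth $K3$ manifold has even real symplectic structures with arbitrarily long necks.
\end{prop}

\begin{proof}
Take general real binary forms $f$ and $g$ of degrees $4$ and $6$ such that $4f^3-27g^2>0$ on $\R P^1$. The rational elliptic surface $S$ given by $y^2=x^3-fx+g$ has irreducible fibres. Its real part has two components, both circle bundles over $\R P^1$. Let $\sigma$ be the zero section and $F$ a real fibre. The class $2\sigma+4F$ is ample. Choose an anti-invariant K\"ahler form in it, so that $F$ has area $2$.

By the equivariant versions of Moser's theorem and of the symplectic neighbourhood theorem, $F$ has a neighbourhood $(\R/\Z\times\R/2\Z)\times\{\pi|w|^2<\epsilon\}$ with the standard form and involution. In the coordinates $q_2=\pi|w|^2$ and $p_2=\arg(w)/2\pi$, the end of $S\setminus F$ becomes $\{0<q_2<\epsilon\}\subset W_\infty$. Glue it to the upper end of $W_R$ by a translation in $q_2$. Glue a second copy to the lower end, in such a way that $(q_2,p_2)\mapsto(-q_2,-p_2)$ extends to a symplectic involution $\kappa$ exchanging the two copies.

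The result $M$ is the fibre sum \cite{Go} of two copies of $S$, which is diffeomorphic to a $K3$ surface. Each of the two components of $\R M$ is made of two copies of a component of $\R S$ cut along a fibre. It is thus a torus, and the second condition of Definition \ref{neck} holds.

The torus $\{q_2=0\}$ splits $M$ into halves $M_\pm$. They satisfy $H_1(M_\pm;\Z)=0$, because $S$ is simply-connected and $\sigma$ meets $F$ once. Let $D_1$, $D_2$ and $D_3$ be chains in $M_+$ bounded by the coordinate circles of $q_1$, $p_1$ and $p_2$. By the Mayer--Vietoris sequence, $H_2(M;\Z)$ is generated by the images of $H_2(M_\pm;\Z)$, on which $\omega$ is even, and by
\[
D_1-\kappa D_1,\qquad D_2-\kappa D_2,\qquad D_3+\kappa D_3.
\]
The first two classes have area $0$. The area of the third is a non-constant affine function of $R$, so it is an even integer for arbitrarily large values of $R$. Finally, $D_2-\kappa D_2$ has intersection number $\pm1$ with $T$, which gives the first condition of Definition \ref{neck}.
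\end{proof}

\begin{theo}\label{examples}
For every $n\geq2$ there is a real projective manifold $(P,c_P)$ of complex dimension $n$ with an even K\"ahler form $\Omega_0$ and even twins $\Omega_k$ of $\Omega_0$, such that $\nu(P,\Omega_k,\R P)\geq k$. For $n=2$, one can take a two-point blow-up of an abelian surface.
\end{theo}

\begin{theo}\label{rational}
The manifold $\C P^2\#13\cpbar$ has an involution $c_X$ and two even twins $\omega'$ and $\omega''$, each K\"ahler for a complex structure making $c_X$ anti-holomorphic, such that $\nu(X,\omega',\R X)>0$ and $\nu(X,\omega'',\R X)=0$.
\end{theo}

These theorems are proved in \S\ref{tori} and \S\ref{proofrational}. Together with Theorem \ref{main} and Proposition \ref{k3}, they imply the two theorems of the introduction.

\section{Proof of the main results}

\subsection{Balls in a neck}\label{balls}

Fix real numbers $a$ and $b$ such that $1$, $a$, $b$ are linearly independent over $\mathbb{Q}$. Choose $\mu>4$ so large that
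\begin{equation}\label{mu}
\mu\cdot\operatorname{dist}(2na+mb,\Z)>4
\end{equation}
for all integer pairs $(m,n)\neq(0,0)$ with $|m|,|n|\leq20$. For $\theta=(s,s',\lambda)$ in $\Theta=\R^2\times(0,\infty)$, put
\[
z_1=\lambda(q_1+sq_2)+\frac{i}{\lambda}(p_1-s'q_2),\qquad
z_2=\frac{q_2}{\mu}+i\mu(p_2-sp_1-s'q_1).
\]
These are linear Darboux coordinates on $\R^4$, and they are real when $s'=0$. Let $x_\pm=(0,\pm R/2,0,0)$. Inverting the coordinates and translating by $x_\pm$, we get symplectic immersions $\iota^\theta_\pm:B\to W_\infty$. Their images lie in $\{|q_2\mp R/2|\leq2\mu\}$. We assume that $R>4\mu+2$. Then the two images are disjoint and contained in the interior of $W'=\{|q_2|\leq R-1\}$.

Let $\theta_k=(a+k,0,5)$ for $k\geq0$. Let $\Pi_k$ be the polygonal path in $\Theta$ with successive vertices
\[
\theta_0,\quad(a,b,5),\quad(a,b,\tfrac15),\quad(a+k,b,\tfrac15),\quad(a+k,b,5),\quad\theta_k.
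\]

\begin{lemma}\label{embedded}
For every $\theta\in\Pi_k$, the maps $\iota_\pm^\theta$ are embeddings.
\end{lemma}

\begin{proof}
We must show that every non-zero period $(m,0,2n,l)$, with $m,n,l\in\Z$, satisfies $|z|>4$. For this vector,
\[
z_1=\lambda m+2in/\lambda,\qquad z_2=i\mu(l-2ns-ms').
\]
If $m=n=0$, then $|z_2|\geq\mu>4$. Otherwise, suppose that $|z_1|\leq4$, so that $|m|,|n|\leq20$. On the first and last segments $\lambda=5$, which forces $m=0$. On the third segment $\lambda=\frac15$, which forces $n=0$. On all five segments we therefore have $2ns+ms'\equiv2na+mb$ modulo $\Z$. So $|z_2|>4$ by \eqref{mu}.
\end{proof}

Let $X_\theta$ be the complex blow-up of $M$ at $x_-$ in the chart $\iota_-^{\theta_0}$ and at $x_+$ in the chart $\iota_+^\theta$. These manifolds form a smooth fibre bundle over $\Theta$. It has a fibrewise involution over the line $\{(s,0,5)\}$. Trivialize it equivariantly over this line, and extend the trivialization to $\Theta$, which retracts onto the line. We obtain one manifold with involution $(X,c_X)$. Let $\omega_k$ be the form on $X$ given by the blow-up along the real balls $\iota_-^{\theta_0}$ and $\iota_+^{\theta_k}$.

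\begin{lemma}\label{twins}
The forms $\omega_k$ and $\omega_0$ are twins.
\end{lemma}

\begin{proof}
By Lemma \ref{embedded}, the path $\Pi_k$ gives a path of symplectic forms from $\omega_0$ to $\omega_k$, and their cohomology class is constant. For the anti-invariant path, first shrink the blow-up at $x_+$ until the corresponding ball is embedded for all $\theta=(s,0,5)$ with $a\leq s\leq a+k$. Then move along this segment, and undo the shrinking.
\end{proof}

\subsection{Crossing the walls -- Proof of Theorem \ref{main}}\label{proofmain}

In this subsection $z_1$ and $z_2$ are the coordinates attached to $\theta=(s,0,5)$. They define a translation invariant real K\"ahler structure on $W_\infty$. Choose a smooth family $(J_s)_{s\in\R}$ in $\J$ which agrees with it on $W'$. This family plays the role of the twistor circle in \cite{Cr}.

\begin{lemma}\label{linear}
Suppose that $R$ is larger than a universal constant $R_0$. Let $x=(0,q_2,0,0)$ with $|q_2|\leq R/2$. A $J_s$-holomorphic annulus of area $1$ with $u(0,0)=x$ exists only if $s\in\frac12\Z$. In that case there are exactly two of them. They have $\rho=1/25$ and are given by
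\[
u_s^\pm(\vartheta,t)=x\pm(\vartheta,0,t,st).
\]
\end{lemma}

\begin{proof}
We first show that $u$ stays in $W'$. The shear
\[
(q_1,q_2,p_1,p_2)\mapsto(q_1-q_2,q_2,p_1,p_2+p_1)
\]
of $W_\infty$ is an isometry between the flat metrics with parameters $s$ and $s+1$. So their injectivity radii are bounded below by some $r_0>0$ independent of $s$. Doubling $u$ as in Lemma \ref{centre}, we get a proper holomorphic curve of area at most $2$ in the interior of $W'$. If $u$ leaves $W'$, this curve meets all the levels of $|q_2|$ between $R/2$ and $R-1$. A metric ball of radius $r_0$ has width $2\mu r_0$ in the $q_2$ direction. So the curve passes through the centres of at least $(R/2-1)/(2\mu r_0)-2$ disjoint such balls in $W'$. Each of them contributes an area of at least $\pi r_0^2$, which is impossible for $R$ large.

The forms $u^*dz_1$ and $u^*dz_2$ are holomorphic on $Z$ and real along the boundary. Hence they are real constant multiples of $d\vartheta+i\rho\,dt$. Integrating along $\partial_0u$, we get
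\[
u^*dz_2=0,\qquad u^*dz_1=5m\,(d\vartheta+i\rho\,dt),
\]
where $m\in\Z$ is the winding number of $q_1$. The area of $u$ is $25m^2\rho=1$. From $t=0$ to $t=1$, the coordinate $p_1$ therefore changes by $1/m$, and $p_2$ by $s/m$. Since $\partial_1u$ lies in the real part, $m=\pm1$ and $s\in\frac12\Z$. This gives the stated maps, and they are solutions.
\end{proof}

For $j\in\Z$, let $A_j$ be the homotopy class of $u_j^+$. Its Maslov index is zero, so it is admissible by the second condition of Definition \ref{neck}.

\begin{lemma}\label{wall}
Let $0\leq k<k'$ be integers, and let $\delta$ be the path $(J_s,x_+)$ with $a+k\leq s\leq a+k'$. Then the classes $A_j$ are pairwise distinct, and $\chi_{A_j}(\delta)=1$ for each of the $k'-k$ integers $j$ in this interval.
\end{lemma}

\begin{proof}
The double of $u_s^+$ has homology class $F+2sT$, where $F$ is the $(q_1,p_1)$-torus. Since $T$ has infinite order, the maps $u_s^+$ are pairwise non-homotopic. The loops $\partial_0u_s^+$ and $\partial_0u_{s'}^-$ have opposite homology classes of infinite order, so $u_s^+$ is not homotopic to any $u^-_{s'}$. By Lemma \ref{linear}, the space $\M^{A_j}_\delta$ is thus reduced to $u_j^+$, at $s=j$.

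It remains to check transversality. The linearized problem has index $0$, so it suffices to show that its kernel is trivial. Let $(\dot s,\dot\rho,\xi)$ be in the kernel and put $f_l=dz_l(\xi)$ for $l=1,2$. These functions are real on $\partial Z$ and vanish at $(0,0)$. Differentiating the equations $dz_l(\partial_tu)=i\rho\,dz_l(\partial_\vartheta u)$ gives
\[
\partial_tf_1-i\rho\,\partial_\vartheta f_1=5i\dot\rho,\qquad
\partial_tf_2-i\rho\,\partial_\vartheta f_2=i\mu\dot s.
\]
The imaginary parts of the left-hand sides have integral zero over $Z$. Hence $\dot\rho=\dot s=0$. Then $f_1$ and $f_2$ are holomorphic and real on the boundary, so they are constant, and $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The forms $\omega_k$ are even by \S\ref{blowups}, and they are twins of $\omega_0$ by Lemma \ref{twins}. The structure $J_a$ is adapted to $\iota_-^{\theta_0}$, and $J_{a+k}$ is adapted to $\iota_+^{\theta_k}$. Join $(J_a,x_-)$ to $(J_a,x_+)$ by moving the point along the $q_2$-axis. Since $a$ is irrational, Lemma \ref{linear} shows that these pairs are free. Continue with the path $(J_s,x_+)$, for $a\leq s\leq a+k$. By Lemma \ref{wall}, the whole path has $\chi_{A_j}=1$ for $k$ different classes $A_j$. Proposition \ref{transfer} gives $k$ different classes $\alpha$ with $N(\alpha)=1$. Thus $\nu(X,\omega_k,\R X)\geq k$.

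Suppose now that $\iota_+^{\theta_k}$ and $\iota_+^{\theta_{k'}}$ are joined by a path of real balls. Choosing adapted structures along it, we get by Lemma \ref{centre} a path of free pairs. It closes up the path of Lemma \ref{wall} into a loop, with $\chi_{A_j}=1$ for $|k'-k|$ classes. Move the base point, through free pairs, to a pair $(J,x_+)$ with $J$ regular. The loop is then homotopic to a loop $\Gamma$ in $\{J\}\times\R M$, so that
\[
\chi_{A_j}=N(A_j)\,(\partial_0A_j\cdot\Gamma).
\]
Hence $|k'-k|\leq\nu(M,\omega,\R M)$. The balls $\iota_+^{\theta_k}$ therefore lie in infinitely many path components.
\end{proof}

\subsection{Tori, continued -- Proof of Theorem \ref{examples}}\label{tori}

Let $M=T^4$ be the torus of \S\ref{exsection}. The constant complex structure with parameter $s=a$ is defined on all of $M$. It is compatible with $\omega$, makes $c_M$ anti-holomorphic, and is adapted to both $\iota_\pm^{\theta_0}$. So $\omega_0$ is a K\"ahler form on $X$, with integral class. By Kodaira's theorem, $M$ is an abelian surface and $X$ is projective. This proves Theorem \ref{examples} for $n=2$. The other forms behave differently.

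\begin{prop}\label{nonkahler}
For $k\geq1$, the form $\omega_k$ tames no complex structure on $X$ for which $c_X$ is anti-holomorphic.
\end{prop}

\begin{proof}
Let $I$ be such a complex structure. As $b_1(X)=4$ is even, $(X,I)$ is a K\"ahler surface. The cup product $\Lambda^4H^1(X;\Z)\to H^4(X;\Z)$ is an isomorphism, so the Albanese map has degree one. Thus $(X,I)$ is a complex torus $V/\Lambda$ blown up twice. The two exceptional classes have the same area, so the second point is not infinitely near the first. These classes are anti-invariant, so both points are real for the induced involution of $V/\Lambda$.

Take one of these points as the origin. Then $V=V_+\oplus V_-$ is the sum of the eigenspaces of the involution. They are rational subspaces, exchanged by $I$. Perturb the linear complex structure, keeping this property, so that it maps no rational line of $V_+$ to a rational line of $V_-$. Blowing up the same points, we get a real complex structure $I'$ on $X$ close to $I$, hence still tamed by $\omega_k$.

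An admissible $I'$-holomorphic annulus would project to a non-constant annulus in $V/\Lambda$. As in Lemma \ref{linear}, the projection is affine. Its derivative in $\vartheta$ is a non-zero vector $e\in\Lambda\cap V_+$. Its derivative in $t$ is $\rho I'e$, and this vector lies in $\frac12\Lambda$ because both boundary loops are real. This contradicts the choice of $I'$. So $\nu(X,\omega_k,\R X)=0$, contrary to Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples} for $n\geq3$]
Let $\widehat X\to X$ be the pullback of the double cover of $M$ obtained by taking $q_1$ in $\R/2\Z$. The involution $c_X$ has a lift which fixes every point over $\R X$. Let $Y=(\C P^1)^{n-2}$, with its standard real structure and with the product $\omega_Y$ of round forms of area $4$. Put
\[
P=(\widehat X\times Y)/(\Z/2\Z),
\]
where the generator acts by the deck transformation on $\widehat X$ and by $w\mapsto-w$ on each factor of $Y$. This is a real $Y$-bundle over $X$, and $\R P$ is a torus bundle over $\R X$.

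The class of $\omega_Y$ on $P$ is twice the first Chern class of the vertical tangent bundle. So the forms $\Omega_k=\omega_k+\omega_Y$ are even. They are twins of $\Omega_0$. The form $\Omega_0$ is an integral K\"ahler form, so $P$ is projective. The fixed points $\{0,\infty\}^{n-2}\subset Y$ define sections of $P\to X$, which we call flat.

Let $\alpha$ be one of the $k$ classes with $N(\alpha)=1$ found in \S\ref{proofmain}. The double cover is non-trivial along its boundary loops. Let $\widehat\alpha$ be its image under the flat section $w=0$. This class is admissible, and it determines $\alpha$. We claim that $N(\widehat\alpha)=1$.

Use the product of a regular $J$ on $X$ and the complex structure of $Y$. A holomorphic annulus in $\widehat\alpha$ projects to one in $\alpha$, of the same area. So it is locally constant in the $Y$ direction. As the cover is non-trivial on it, it lies in a flat section. Now consider the hypersurface $\{w_i=\infty\}$ of $\R P$. The first boundary loop misses it if $w_i=0$. If $w_i=\infty$, the loop lies in it with non-orientable normal line, so their intersection number modulo $2$ is $1$. Hence the section must be $w=0$, and the solutions in $\widehat\alpha$ correspond exactly to those in $\alpha$.

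These solutions are regular. Indeed, the vertical part of the linearization has index $0$. Its kernel consists of holomorphic functions on the double cover of $Z$ which are real on the boundary and odd under the deck transformation, and such functions vanish. So the moduli space of the class $\widehat\alpha$ is cut out transversally, and $N(\widehat\alpha)=N(\alpha)=1$. Thus $\nu(P,\Omega_k,\R P)\geq k$.
\end{proof}

\subsection{Rational surfaces -- Proof of Theorem \ref{rational}}\label{proofrational}

Consider the quartic del Pezzo surface in $\C P^4$ given by
\[
x_1^2+x_2^2+x_3^2+x_4^2=x_0^2,\qquad x_1^2+2x_2^2+3x_3^2=x_4^2.
\]
Its real part consists of two spheres. Its pencil of quadrics contains a cone of signature $(2,2)$, whose ruling gives a real conic bundle. Let $f$ be the class of a fibre. The hyperplane section $x_1=0$ is a smooth anticanonical curve of genus one, with one real circle on each sphere.

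Blow up two very general pairs of conjugate points of this curve. Call $M$ the resulting surface and $Q$ the strict transform of the curve. Then $Q=-K_M$, $Q^2=0$ and $Q\cdot f=2$. By the generality of the points, the normal bundle of $Q$ is not torsion, and each singular fibre is a pair of $(-1)$-curves. We will use two facts.
\begin{enumerate}
\item[(a)] An irreducible curve $D\neq Q$ with $Q\cdot D=0$ is a smooth rational $(-2)$-curve. Indeed, if $D^2\geq0$, the Hodge index theorem makes $D$ proportional to $Q$. As $D$ is disjoint from $Q$, the normal bundle of $Q$ would then be torsion. So $D^2<0$, and adjunction applies.
\item[(b)] Any two anti-invariant classes have even intersection number. Indeed, they are classes of real divisors, and $H_1(\R M;\Z/2\Z)=0$.
\end{enumerate}

The class $H=f+200\,Q$ has square $800$. It is ample by Nakai's criterion, because $f$ and $Q$ are nef and $Q$ is positive on every component of a fibre. By Ein and Lazarsfeld \cite{EL}, an irreducible curve $D$ with multiplicity $m$ at a very general point of $M$ satisfies $D^2\geq m(m-1)$. If $m\geq2$, the Hodge index theorem gives $H\cdot D\geq20m$. If $m=1$ and the point is not on $Q$, then $Q\cdot D\geq1$ by (a), so $H\cdot D\geq200$. Thus $H-20E$ is nef on the blow-up of $M$ at a very general point. Such points are dense in $\R M$.

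Let $X$ be the blow-up of $M$ at four such real points outside $Q$, two on each sphere. It is diffeomorphic to $\C P^2\#13\cpbar$, and $\R X$ consists of two Klein bottles. By averaging, $H-5\sum E_i$ is nef. Since $H-\epsilon\sum E_i$ is ample for small $\epsilon>0$, the class $H-4\sum E_i$ is ample. Choose an anti-invariant K\"ahler form in the ample class
\[
\Xi=H-4\sum E_i+2Q.
\]
It is even by (b), and $\Xi\cdot Q=2$.

Take a holomorphic annulus of area $1$ whose boundary loops lie on different Klein bottles. Its double covers an irreducible real curve $D$ with $\Xi\cdot D\leq2$, which forces $Q\cdot D=0$. The real part of $D$ is disconnected, so $D$ is not a smooth rational curve. By (a), $D=Q$, and the covering has degree one. Hence the annulus is one of the two halves of $Q$. These halves have Maslov index $0$. They are regular, because the normal bundle of $Q$ is non-trivial of degree zero and so has no $H^1$.

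We now make two choices of the four points. In the first, the circle of $\R Q$ separates the two points on each sphere. Each circle then has infinite order in the homology of its Klein bottle. So the two halves of $Q$ are admissible. They are not homotopic, since they induce opposite orientations on $\R Q$. Therefore $\nu>0$. In the second choice, the two points on each sphere lie on the same side of the circle. The circles are then contractible in $\R X$, no holomorphic annulus is admissible, and $\nu=0$.

The two configurations are joined by a path of configurations of distinct real points. Trivializing the corresponding family of real surfaces, we obtain two cohomologous anti-invariant forms $\omega'$ and $\omega''$ on one manifold $(X,c_X)$. For small $\epsilon$, the whole family carries anti-invariant K\"ahler forms in the class $H-\epsilon\sum E_i$. By convexity, $\omega'$ and $\omega''$ are joined to the two ends of such a family through anti-invariant K\"ahler forms. So they are joined by a path of anti-invariant symplectic forms. On a blow-up of $\C P^2$, any two cohomologous symplectic forms joined by a path of symplectic forms are also joined by a path of cohomologous ones \cite{McD2}. Hence $\omega'$ and $\omega''$ are twins, which proves Theorem \ref{rational}.\qed

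\end{document}
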